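\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[mathscr]{eucal}
\usepackage[bookmarks,bookmarksnumbered]{hyperref}

\numberwithin{equation}{section}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\ot}{\bar\otimes}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\C}{\mathbb C}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

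\begin{document}

\title[W$^*$-superrigidity for lattices in products of trees]
{W$^*$-superrigidity for lattices in products of trees and hyperbolic graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a lattice in the product of the automorphism groups of $n\ge 2$ regular trees of finite degree at least three, and assume that $\Gamma$ acts faithfully on each tree. We prove that $\Gamma$ is W$^*$-superrigid: if $L(\Lambda)\cong L(\Gamma)^t$ for a countable group $\Lambda$ and some $t>0$, then $t=1$ and the isomorphism is given by a group isomorphism, a character and a unitary conjugacy. The theorem holds more generally for lattices in products of totally disconnected groups that act properly on hyperbolic graphs and have trivial amenable radical. It applies to the finitely presented simple groups of Burger and Mozes and to simple Kac--Moody groups with hyperbolic Weyl group, including groups with property (T).
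\end{abstract}

\maketitle

\section{Introduction}

The von Neumann algebra $L(\Gamma)$ of a countable group $\Gamma$ is generated by the unitaries $\{u_\gamma\}_{\gamma\in\Gamma}$ of the left regular representation. A basic problem is to decide how much of $\Gamma$ can be read off from $L(\Gamma)$. Often the answer is very little. By A. Connes' theorem all icc amenable groups give the same algebra \cite{Co76}, and by a theorem of K. Dykema so do all free products of two infinite amenable groups \cite{Dy93}.

At the other extreme are the {\it W$^*$-superrigid} groups, which are determined by their von Neumann algebra among all countable groups. The first ones were generalized wreath products, found by A. Ioana, S. Popa and S. Vaes \cite{IPV10}. Further examples include left-right wreath products \cite{BV12}, certain amalgamated free products \cite{CI17}, and wreath-like products with property (T) \cite{CIOS21}. Property (T) by itself does not imply W$^*$-superrigidity, see \cite{Zh26}. On the other hand, the recent preprints \cite{OA26a,OA26b} prove it for icc groups commensurable with property (T) lattices in algebraic groups over local fields of characteristic zero.

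For products of negatively curved groups, what one typically recovers is the product structure. N. Monod and Y. Shalom discovered this phenomenon in orbit equivalence \cite{MS02}. I. Chifan, R. de Santiago and T. Sinclair showed that a group with the same von Neumann algebra as a product of icc hyperbolic groups is itself a product \cite{CdSS15}. D. Drimbe proved the corresponding statement for product actions of hyperbolic property (T) groups \cite{Dr19}, see also \cite{DD25}. The factors themselves cannot be recovered in general: by Dykema's theorem, $\mathbb F_2\times\mathbb F_2$ is not W$^*$-superrigid.

The group $\mathbb F_2\times\mathbb F_2$ is a reducible lattice in a product of two automorphism groups of trees. Such products also contain irreducible lattices, among them the finitely presented simple groups of M. Burger and S. Mozes \cite{BM00}. Their von Neumann algebras are prime by the work of Drimbe, D. Hoff and Ioana \cite{DHI16}. In this paper we show that for these lattices the von Neumann algebra remembers the factors of the ambient product, and through them the whole group.

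\begin{definition}\label{D:main}
\leavevmode
\begin{itemize}
\item An icc group $\Gamma$ is {\it W$^*$-superrigid} if the following holds for every countable group $\Lambda$, every $t>0$ and every $*$-isomorphism $\theta:L(\Lambda)\to L(\Gamma)^t$. We have $t=1$, and there are an isomorphism $\delta:\Lambda\to\Gamma$, a character $\chi:\Lambda\to\mathbb T$ and a unitary $w\in L(\Gamma)$ such that
$$\theta(v_s)=\chi(s)\,w u_{\delta(s)}w^*\quad\text{for all }s\in\Lambda.$$
Here $\{v_s\}_{s\in\Lambda}$ are the canonical unitaries of $L(\Lambda)$.
\item We write $\mathscr H$ for the class of second countable, totally disconnected, locally compact groups that act continuously and properly on a connected hyperbolic graph of bounded degree.
\end{itemize}
\end{definition}

\begin{main}\label{A}
Let $n\ge 2$ and let $G_1,\dots,G_n\in\mathscr H$ be non-trivial groups with trivial amenable radical. Let $\Gamma<G_1\times\dots\times G_n$ be a lattice whose projection to $G_i$ is injective, for every $1\le i\le n$.

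Then $\Gamma$ is icc and W$^*$-superrigid.
\end{main}

The lattice is not assumed to be cocompact, finitely generated or linear, and property (T) plays no role. The main examples are the following.

\begin{mcor}\label{B}
The following groups are W$^*$-superrigid.
\begin{enumerate}
\item Lattices in $\Aut(T_1)\times\dots\times\Aut(T_n)$ that act faithfully on each $T_i$, where $n\ge 2$ and the $T_i$ are regular trees of finite degree at least three.
\item The finitely presented, torsion-free, simple groups of Burger and Mozes.
\item The quotients by their centers of split simply connected Kac--Moody groups over sufficiently large finite fields, provided the Weyl group is irreducible and non-elementary hyperbolic.
\end{enumerate}
In particular, there are infinite, finitely presented, simple groups with property (T) that are W$^*$-superrigid.
\end{mcor}

To our knowledge, no infinite simple group was previously known to be W$^*$-superrigid. The groups in (2) and (3) are not linear over any field, so they are not covered by \cite{OA26a,OA26b}. The groups in (1) and (2) are measure equivalent to products of free groups, so they are far from rigid for measure equivalence. The example of $\mathbb F_2\times\mathbb F_2$ shows that faithfulness cannot be dropped in (1).

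\begin{mcor}\label{C}
Let $\Gamma$ be as in Theorem \ref{A}. Then $L(\Gamma)$ has trivial fundamental group, and $\Out(L(\Gamma))\cong\operatorname{Hom}(\Gamma,\mathbb T)\rtimes\Out(\Gamma)$. Moreover, every countable group $\Lambda$ with $C^*_r(\Lambda)\cong C^*_r(\Gamma)$ is isomorphic to $\Gamma$.
\end{mcor}

{\bf Comments on the proof of Theorem \ref{A}.}
Suppose that $t=1$, so that $M=L(\Gamma)=L(\Lambda)$, and view $\Gamma$ as a dense subgroup of $H=G_1$. Let $K<H$ be a compact open subgroup and put $P=L(\Gamma\cap K)$. As in \cite{PV09,IPV10}, consider the comultiplication $\Delta:M\to M\ot M$ given by $\Delta(v_s)=v_s\otimes v_s$.

The first step is to show that
\begin{equation}\label{i1}
\Delta(P)\prec M\ot P.
\end{equation}
This parallels the first step in \cite{Dr19}. We induce from $\Gamma$ to the ambient product in order to create commuting subalgebras, in the spirit of \cite{Sh00,DHI16}. We then apply the locally compact version, due to A. Brothier, T. Deprez and Vaes \cite{BDV17}, of the relative strong solidity theorem of Popa and Vaes \cite{PV11,PV12}.

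In \cite{CdSS15,DHI16,Dr19}, relations like \eqref{i1} are turned into subgroups of $\Lambda$ by an ultrapower argument that needs a large relative commutant. Here $P'\cap M=\C$, and we argue differently. The group $H$ acts on $\cM=L^\infty(H)\rtimes\Gamma$ by right translations, and $\Lambda$ acts by conjugation. We use \eqref{i1} to find $\Lambda$-invariant elements of $\cM\ot\cM$ with bounded partial trace. Their slices generate a subalgebra $\cA\subset\cM$, which is a semifinite analogue of the Kronecker factor of an ergodic action. Passing to $\Lambda$-invariant elements of a tensor square is modeled on the composition of couplings in \cite{Fu99,MS02,IPR19}. A compactness property of $\cA$ implies that both $H$ and $\Lambda$ act ergodically on it.

Next we prove that two such commuting ergodic actions force $\cA$ to be abelian. Hence $\cA$ is a second copy of $L^\infty(H)$, on which $\Lambda$ acts through a homomorphism $\Lambda\to H$. This is a non-commutative counterpart of the way irreducibility is used in \cite{MS02}.

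Finally, $\cA$ gives a projection valued measure on $H$ that acts on $L^2(M)$ and is equivariant for $\Lambda$ on the left and for $\Gamma$ on the right. Another application of \cite{BDV17} shows that this measure has an atom. Counting dimensions, we find that the range of the atom is spanned by a single vector. This vector is the unitary $w$ of Definition \ref{D:main}.

\section{Preliminaries}

\subsection{Terminology}
Von Neumann algebras have separable predual, and locally compact groups are second countable. A {\it tracial} von Neumann algebra comes with a faithful normal tracial state $\tau$, and a {\it semifinite} one with a faithful normal semifinite trace $\Tr$. For a tracial inclusion $Q\subset N$ we write $E_Q$ for the conditional expectation and $\mathcal N_N(Q)$ for the normalizer. The basic construction $\langle N,e_Q\rangle=(JQJ)'\subset\mathbb B(L^2(N))$ carries the trace given by $\Tr(xe_Qy)=\tau(xy)$.

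An inclusion $Q\subset N$ of II$_1$ factors has an amplification $Q^t\subset N^t$, well defined up to unitary conjugacy in $N^t$. The same holds for a unital embedding of II$_1$ factors. Amplifying does not affect relative commutants, nor the notions of intertwining and relative amenability recalled below.

An action is {\it ergodic} if its fixed point algebra is $\C$. Partial traces and integrals of positive elements are taken in the extended positive cone \cite[Section IX.4]{Ta03}. By uniqueness of the spectral resolution, an element of this cone that is fixed by an ergodic action is a scalar in $[0,\infty]$.

For a unimodular locally compact group $H$, we put $(\lambda_g\xi)(h)=\xi(g^{-1}h)$ and $(\rho_g\xi)(h)=\xi(hg)$ for $\xi\in L^2(H)$. Then $L(H)=\lambda(H)''=\rho(H)'$.

\subsection{Intertwining-by-bimodules}

\begin{theorem}[\cite{Po03}]\label{corner}
Let $\cR$ be tracial, let $A\subset q\cR q$ and $\cR_0\subset\cR$ be von Neumann subalgebras, and let $\cU\subset\cU(A)$ be a group that generates $A$. The following are equivalent.
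\begin{enumerate}
\item There are a finite set $F\subset\cR$ and $\kappa>0$ with $\sum_{a,b\in F}\|E_{\cR_0}(a^*ub)\|_2^2\ge\kappa$ for all $u\in\cU$.
\item The algebra $A'\cap q\langle\cR,e_{\cR_0}\rangle q$ contains a non-zero projection of finite trace.
\item The space $qL^2(\langle\cR,e_{\cR_0}\rangle)q$ contains a non-zero $\cU$-central vector.
\end{enumerate}
\end{theorem}

In this case we write $A\prec\cR_0$. We write $A\prec^s\cR_0$ if $Az\prec\cR_0$ for all non-zero projections $z\in A'\cap q\cR q$.

\begin{lemma}[{\cite[Lemmas 3.5 and 3.7]{Va08}}]\label{va}
Let $A,\cR_0,\cR_1$ be unital von Neumann subalgebras of a tracial algebra $\cR$, with $A\prec\cR_0$. Then $\cR_0'\cap\cR\prec A'\cap\cR$. If also $\cR_0\prec^s\cR_1$, then $A\prec\cR_1$.
\end{lemma}

We will mostly intertwine into subalgebras of the following form.

\begin{notation}\label{N:tight}
Let $p:\Gamma\to H$ be a homomorphism from a countable group to a totally disconnected locally compact group. Let $K<H$ be a compact open subgroup and $\Sigma=p^{-1}(K)$. Given a trace preserving action of $\Gamma$ on a tracial algebra $B$, put $\cR=B\rtimes\Gamma$ and $\cR_0=B\rtimes\Sigma$.

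The letter $C$ will stand for a compact subset of $H$ with $CK=C$. Let $\Pi_C$ be the projection of $L^2(\cR)$ onto the closed span of $\{Bu_\gamma\mid p(\gamma)\in C\}$. Since $p^{-1}(C)$ is a finite union of cosets $\gamma\Sigma$, the projection $\Pi_C$ is a finite sum of projections $u_\gamma e_{\cR_0}u_\gamma^*$. We call a set $S\subset L^2(\cR)$ {\it $p$-tight}, or simply {\it tight}, if $\sup_{\xi\in S}\|\xi-\Pi_C\xi\|_2\to0$ as $C$ increases to $H$.
\end{notation}

The next lemma is a variant of the results in \cite[Section 2]{Va10}.

\begin{lemma}\label{tight}
In Notation \ref{N:tight}, let $A\subset q\cR q$ be generated by a group of unitaries $\cU$.
\begin{enumerate}
\item $A\prec\cR_0$ if and only if $\inf_{u\in\cU}\|\Pi_Cu\|_2>0$ for some $C$.
\item If $S_1,S_2\subset\cR$ are norm bounded and tight, then $S_1S_2$ is tight.
\item There is a projection $z\in A'\cap q\cR q$ such that $\cU z$ is tight and $A(q-z)\nprec\cR_0$. It commutes with every unitary $v\in q\cR q$ such that $\cU v\subset F\cU$ for a finite set $F\subset\cR$.
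\item $A\prec^s\cR_0$ if and only if $\cU$ is tight.
\end{enumerate}
\end{lemma}

{\it Proof.}
(1) By approximation and $B$-bimodularity, in Theorem \ref{corner}(1) we may take $F\subset\{u_\gamma\}_{\gamma\in\Gamma}$. Every set $\gamma\Sigma\gamma'$ lies in some $p^{-1}(C)$, and every $p^{-1}(C)$ is a finite union of such sets.

(2) For fixed $C$, the set $\Pi_C(S_2)$ is norm bounded. So we can approximate $xy$ in $\|\cdot\|_2$, uniformly for $x\in S_1$ and $y\in S_2$, first by $x\Pi_C(y)$ and then by $\Pi_{C'}(x)\Pi_C(y)$. The last element is in the range of $\Pi_{C'C}$.

(3) The vectors $\xi\in qL^2(\cR)$ for which $\cU\xi$ is tight form a closed subspace. It is invariant under left multiplication by $\cU$ and under right multiplication by $B$ and the $u_\gamma$. Hence it equals $zL^2(\cR)$ for a projection $z\in A'\cap q\cR q$. If $v$ is as in the statement, then $\cU vz\subset F\cU z$ is tight by (2). Thus $vzv^*\le z$, and equality holds because the traces agree.

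Suppose that $A(q-z)\prec\cR_0$. Take a non-zero projection $e\le q-z$ of finite trace in $\langle\cR,e_{\cR_0}\rangle$ that commutes with $A$. Take $x\in\cR$ such that the vector $\xi=e(x)\in L^2(\cR)$ is non-zero. For $u\in\cU$ we have
$$\|(1-\Pi_C)u\xi\|_2^2=\Tr\big((1-\Pi_C)\,e\,uxe_{\cR_0}x^*u^*e\big)\le\|x\|^2\Tr((1-\Pi_C)e).$$
The right side tends to $0$. So $\xi\in zL^2(\cR)$, which contradicts $e\le q-z$.

(4) If $A\prec^s\cR_0$, then $z=q$ in (3). If $\cU$ is tight, then so is $\cU z'$ for every projection $z'\in A'\cap q\cR q$, and (1) applies.
\hfill$\blacksquare$

\subsection{Relative strong solidity}
Following \cite{OP07}, a subalgebra $A\subset q\cR q$ is {\it amenable relative to} $\cR_0$ if $q\langle\cR,e_{\cR_0}\rangle q$ has an $A$-central positive functional that agrees with $\tau$ on $q\cR q$. For such a functional, it suffices to check centrality on a generating group of unitaries. Hyperbolicity enters our proof only through the following theorem.

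\begin{theorem}[\cite{BDV17}]\label{rss}
In Notation \ref{N:tight}, assume that $H\in\mathscr H$. If $A\subset q\cR q$ is amenable relative to $\cR_0$, then $A\prec\cR_0$ or $\mathcal N_{q\cR q}(A)''$ is amenable relative to $\cR_0$.
\end{theorem}

Since \cite[Theorem F]{BDV17} is stated for coactions, we explain the translation. We may replace $H$ by the closure of $p(\Gamma)$. Groups in $\mathscr H$ are weakly amenable and have property (S), see \cite{BDV17}, and these are the hypotheses of that theorem. Consider the coaction $\Phi(bu_\gamma)=bu_\gamma\otimes\lambda_{p(\gamma)}$. Make $\mathcal L=L^2(\cR)\otimes L^2(H)$ an $\cR$-bimodule by $x\cdot\xi\cdot y=\Phi(x)\xi(y\otimes1)$. The algebra $A$ is called $\Phi$-amenable if $\Phi(q)(\cR\ot\mathbb B(L^2(H)))\Phi(q)$ has a $\Phi(A)$-central positive functional whose composition with $\Phi$ equals $\tau$ on $q\cR q$. The theorem says that if $A$ is $\Phi$-amenable, then $q\cdot\mathcal L\cdot q$ has a non-zero $A$-central vector or $\mathcal N_{q\cR q}(A)''$ is $\Phi$-amenable.

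For an open subgroup $K'<K$, the sub-bimodule $L^2(\cR)\otimes\ell^2(H/K')$ is isomorphic to $L^2(\langle\cR,e_{B\rtimes p^{-1}(K')}\rangle)$. These sub-bimodules have dense union in $\mathcal L$, so an $A$-central vector gives $A\prec\cR_0$. Relative amenability provides almost central, almost tracial vectors in $L^2(\cR)\otimes\ell^2(H/K)$ by \cite[Theorem 2.1]{OP07}, and so it implies $\Phi$-amenability. The converse holds because $\Phi(\cR)$ and $1\otimes\ell^\infty(H/K)$ generate a copy of $\langle\cR,e_{\cR_0}\rangle$.

The following consequence is proved as in \cite[Lemma 5.2]{KV15}.

\begin{lemma}\label{commuting}
In the setting of Theorem \ref{rss}, let $A_1,A_2\subset q\cR q$ be commuting subalgebras with $A_1\nprec\cR_0$ and $A_2\nprec\cR_0$. Then $A_1\vee A_2$ is amenable relative to $\cR_0$.
\end{lemma}

{\it Proof.} By \cite[Corollary F.14]{BO08} there is an abelian subalgebra $A_0\subset A_1$ with $A_0\nprec\cR_0$. Theorem \ref{rss} applied to $A_0$ shows that $A_2$ is amenable relative to $\cR_0$. Now apply Theorem \ref{rss} to $A_2$.
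\hfill$\blacksquare$

\subsection{Lattices in products}
We use three standard facts, see \cite[Chapter I]{Ra72}. A lattice is a lattice in every closed subgroup that contains it. It meets every open subgroup in a lattice. The closure of its projection to a direct factor has finite covolume in that factor.

\begin{lemma}[\cite{BDL14}]\label{density}
Let $H$ be a locally compact group with trivial amenable radical. A closed amenable subgroup of $H$ that is normalized by a closed subgroup of finite covolume is trivial.
\end{lemma}

Indeed, the conjugates of such a subgroup carry an amenable invariant random subgroup. By the main theorem of \cite{BDL14}, amenable invariant random subgroups are contained in the amenable radical.

Let $\Gamma$ be as in Theorem \ref{A}. The closure of its projection to $G_i$ belongs to $\mathscr H$, is non-trivial, and has trivial amenable radical by Lemma \ref{density}. We may therefore replace $G_i$ by this closure.

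\begin{notation}\label{N:lattice}
From now on $\Gamma<G=G_1\times\dots\times G_n$ is as in Theorem \ref{A}, and the projections $p_i:\Gamma\to G_i$ have dense image. The groups $G_i$ are unimodular and non-amenable. We fix compact open subgroups $K_i<G_i$ and put
$$\Sigma_i=p_i^{-1}(K_i),\qquad M=L(\Gamma),\qquad P_i=L(\Sigma_i).$$
Each $\Sigma_i$ is commensurated by $\Gamma$. The group $\bigcap_{j\ne i}\Sigma_j$ is a lattice in a non-compact group, so it is infinite.
\end{notation}

\begin{lemma}\label{irreducible}
For every $i$ and every compact open subgroup $K<G_i$, we have $L(p_i^{-1}(K))'\cap M=\C$. In particular, $\Gamma$ is icc and the $P_i$ are II$_1$ factors.
\end{lemma}

{\it Proof.} We must show that an element $\gamma\in\Gamma$ that commutes with a finite index subgroup $\Sigma$ of $p_i^{-1}(K)$ is trivial. Take $j\ne i$. The closure of $p_j(\Sigma)$ has finite covolume in $G_j$ and normalizes the closed abelian group generated by $p_j(\gamma)$. Lemma \ref{density} gives $p_j(\gamma)=e$, and hence $\gamma=e$.
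\hfill$\blacksquare$

\begin{lemma}\label{regular}
Let $\Gamma'=\Gamma$ and $I=\{1,\dots,n\}$, or let $\Gamma'=\Sigma_1$ and $I=\{2,\dots,n\}$. Let $\cR=B\rtimes\Gamma'$ be a tracial crossed product that is a factor.
\begin{enumerate}
\item If $i\in I$, then $\cR$ is not amenable relative to $B\rtimes(\Gamma'\cap\Sigma_i)$.
\item If $A\subset q\cR q$ is amenable and regular, then there is a finite set $F\subset\Gamma'$ such that $\inf_{a\in\cU(A)}\sum_{\gamma\in F}\|E_B(u_\gamma^*a)\|_2^2>0$.
\end{enumerate}
\end{lemma}

{\it Proof.} (1) Otherwise there is a $\Gamma'$-invariant mean on $\Gamma'/(\Gamma'\cap\Sigma_i)$, and hence on $G_i/K_i$. Averaging functions over $K_i$ on the right, we get a $\Gamma'$-invariant mean $m$ on the space of bounded functions on $G_i$ on which left translation is norm continuous. The group $\Gamma'$ is a lattice in a group $G'$ that has $G_i$ as a direct factor. The mean $\int_{G'/\Gamma'}g\cdot m$ is then $G_i$-invariant, which contradicts the non-amenability of $G_i$.

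(2) Let $i\in I$. By (1) and \cite[Lemma 2.6(2)]{DHI16}, $q\cR q$ is not amenable relative to $B\rtimes(\Gamma'\cap\Sigma_i)$. So $A\prec B\rtimes(\Gamma'\cap\Sigma_i)$ by Theorem \ref{rss}. The projection given by Lemma \ref{tight}(3) is non-zero and commutes with the normalizer of $A$, so it equals $q$. Thus $\cU(A)$ is $p_i$-tight. This is also trivially true when $i\notin I$. Since $\Gamma$ is discrete, $\bigcap_ip_i^{-1}(C_i)$ is finite for all compact sets $C_i\subset G_i$, and the conclusion follows.
\hfill$\blacksquare$

\section{From commuting ergodic actions to translation actions}

The result of this section will produce a homomorphism from the unknown group $\Lambda$ to $G_1$. The operator $V$ in its proof is the Galois map of the theory of Galois objects, see \cite{DC11}. The abelian normal subgroup appears in the same way as in the work of P. Etingof and S. Gelaki on finite groups with equivalent representation categories \cite{EG01}, see also \cite{Da01,IK02}. We give a direct proof.

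\begin{theorem}\label{translation}
Let $H$ be a unimodular locally compact group whose compact normal subgroups and abelian normal subgroups are all trivial. Let $(\cA,\Tr)$ be semifinite. Let $\alpha$ be a continuous action of $H$ and $\beta$ an action of a group $\Lambda$ on $\cA$. Assume that the two actions commute, preserve $\Tr$ and are both ergodic, and that
\begin{equation}\label{integrable}
\int_H\alpha_h(a)\,dh=\Tr(a)1\quad\text{for all }a\in\cA_+.
\end{equation}

Then there are a $*$-isomorphism $\iota:L^\infty(H)\to\cA$ and a homomorphism $\varphi:\Lambda\to H$ such that
$$\alpha_h(\iota(f))=\iota(f(\,\cdot\,h))\quad\text{and}\quad\beta_s(\iota(f))=\iota(f(\varphi(s)^{-1}\,\cdot\,))$$
for all $f\in L^\infty(H)$, $h\in H$ and $s\in\Lambda$.
\end{theorem}

{\it Proof.} Let $\cA$ act on $\cH=L^2(\cA)$ by left multiplication. Let $\pi$ and $\sigma$ be the unitary representations on $\cH$ given by $\alpha$ and $\beta$. By ergodicity, each of the sets $\cA\cup\pi(H)$ and $\cA\cup\sigma(\Lambda)$ generates $\mathbb B(\cH)$.

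By \eqref{integrable} and polarization, the formula
$$V(a\otimes c)(h)=c\,\alpha_h(a),\qquad a,c\in\cA\cap L^2(\cA),$$
defines an isometry $V:\cH\otimes\cH\to L^2(H,\cH)=L^2(H)\otimes\cH$. For $b\in\cA$, $s\in\Lambda$ and $g\in H$, it satisfies
\begin{equation}\label{V}
\begin{aligned}
V(1\otimes b)&=(1\otimes b)V,& V(\sigma_s\otimes\sigma_s)&=(1\otimes\sigma_s)V,\\
V(\pi_g\otimes1)&=(\rho_g\otimes1)V,\qquad& V(1\otimes\pi_g)&=(\lambda_g\otimes\pi_g)V.
\end{aligned}
\end{equation}
For $b\in\cA$, define $D_b\in L^\infty(H)\ot\mathbb B(\cH)$ by $(D_b\xi)(h)=\xi(h)\alpha_h(b)$. Then
\begin{equation}\label{Db}
D_bV(a\otimes c)=V(ab\otimes c).
\end{equation}

{\bf Claim 1.} $V$ is unitary.

{\it Proof of Claim 1.} The first line of \eqref{V} gives $VV^*=z\otimes1$ for a non-zero projection $z\in\mathbb B(L^2(H))$. By the second line, $z$ commutes with $\rho(H)$. By \eqref{Db}, $z\otimes1$ commutes with every $D_b$. Hence $z$ commutes with multiplication by the continuous functions $h\mapsto\omega(\alpha_h(b))$, for $\omega\in\cA_*$.

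These functions are invariant under $\ker\alpha$, and by \eqref{integrable} some of them are non-zero and integrable. So $\ker\alpha$ is compact, and therefore trivial. Thus the functions separate the points of $H$ and generate $L^\infty(H)$. Since $L^\infty(H)\cup\rho(H)$ acts irreducibly, we get $z=1$.
\hfill$\square$

Using leg numbering, consider the two unitaries $\cH^{\otimes3}\to L^2(H\times H,\cH)$ given by
\begin{equation}\label{orders}
\begin{aligned}
V_{23}V_{13}(a\otimes b\otimes c)(g,h)&=c\,\alpha_g(a)\alpha_h(b),\\
V_{13}V_{23}(a\otimes b\otimes c)(g,h)&=c\,\alpha_h(b)\alpha_g(a).
\end{aligned}
\end{equation}
Both commute with $\cA$ acting on the third leg, and both carry $\sigma_s^{\otimes3}$ to $1\otimes1\otimes\sigma_s$. So there is a unitary $\Omega$ on $L^2(H)\otimes L^2(H)$ with
\begin{equation}\label{RTT}
V_{23}V_{13}=\Omega_{12}V_{13}V_{23}.
\end{equation}
Both unitaries also carry $\pi_g\otimes\pi_h\otimes1$ to $\rho_g\otimes\rho_h\otimes1$, and $1\otimes1\otimes\pi_g$ to $\lambda_g\otimes\lambda_g\otimes\pi_g$. Therefore $\Omega\in L(H)\ot L(H)$, and $\Omega$ commutes with $\lambda_g\otimes\lambda_g$ for all $g\in H$. Exchanging the first two legs in \eqref{RTT} gives $\Omega_{21}=\Omega^*$.

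{\bf Claim 2.} $\Omega=1$.

{\it Proof of Claim 2.} Let $\Delta_H(\lambda_g)=\lambda_g\otimes\lambda_g$ be the comultiplication of $L(H)$. For $x\in\mathbb B(\cH)$ put $\Psi(x)=V(1\otimes x)V^*$. By \eqref{V}, $\Psi(b)=1\otimes b$ and $\Psi(\pi_g)=\lambda_g\otimes\pi_g$. Checking on these generators, we see that $\Psi$ takes values in $L(H)\ot\mathbb B(\cH)$ and that $(\Delta_H\otimes\id)\Psi=(\id\otimes\Psi)\Psi$.

View $V$ as an element of $\mathbb B(\cH,L^2(H))\ot\mathbb B(\cH)$. Then \eqref{RTT} says that $(\id\otimes\Psi)(V)=\Omega_{12}V_{13}$. Applying $\Delta_H$ to the second leg of this identity gives the same result as applying $\Psi$ to the third. Thus $(\id\otimes\Delta_H)(\Omega)V_{14}=\Omega_{12}\Omega_{13}V_{14}$, that is,
\begin{equation}\label{bichar}
(\id\otimes\Delta_H)(\Omega)=\Omega_{12}\Omega_{13}.
\end{equation}
The left side is symmetric in the last two legs, so the unitaries $\Omega_{12}$ and $\Omega_{13}$ commute. Hence the slices $(\id\otimes\omega)(\Omega)$, for $\omega\in L(H)_*$, generate an abelian von Neumann algebra $D\subset L(H)$. Since $\Omega_{21}=\Omega^*$, we have $\Omega\in D\ot D$. Since $\Omega$ commutes with every $\lambda_g\otimes\lambda_g$, the algebra $D$ is normalized by $\lambda(H)$. So $\{g\in H\mid\lambda_g\in D\}$ is an abelian normal subgroup, and is trivial.

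Disintegrate $\Omega$ over the first copy of $D$ into unitaries $\Omega_x\in D$. By \eqref{bichar}, $\Delta_H(\Omega_x)=\Omega_x\otimes\Omega_x$ for almost every $x$. The only unitaries of $L(H)$ with this property are the $\lambda_g$ \cite[Theorem VII.3.9]{Ta03}. Hence $\Omega_x=1$ almost everywhere.
\hfill$\square$

By Claim 2, the two continuous functions in \eqref{orders} coincide. Evaluating at $g=h=e$ shows that $\cA$ is abelian, say $\cA=L^\infty(Y)$. Since $V$ commutes with $1\otimes\cA$, it is a measurable field of unitaries $V_y:\cH\to L^2(H)$. By \eqref{V}, \eqref{Db} and separability, for almost every $y\in Y$ we have $V_y\pi_gV_y^*=\rho_g$ for all $g\in H$, and $V_y\cA V_y^*\subset L^\infty(H)$. This inclusion is an equality because $\cA$ is maximal abelian in $\mathbb B(\cH)$.

Fix such a $y$ and put $\iota=\Ad V_y^*$. An automorphism of $L^\infty(H)$ that commutes with all right translations is the left translation by a unique element of $H$. This defines $\varphi$.
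\hfill$\blacksquare$

\section{From invariant kernels to compactness}

For a probability measure preserving action, the slices of the invariant functions on the square generate the maximal compact factor. We need a version of this fact for actions that preserve an infinite trace.

Let $\beta$ be a trace preserving action of a countable group $\Lambda$ on a semifinite algebra $(\cM,\Tr)$. For $k\in\cM\ot\cM$ and $x\in L^1(\cM)$, consider the slice
$$T_k(x)=(\Tr(x\,\cdot\,)\otimes\id)(k)\in\cM.$$

\begin{definition}
An {\it invariant kernel} is a positive element $k\in\cM\ot\cM$ such that $(\beta_s\otimes\beta_s)(k)=k$ for all $s\in\Lambda$, and such that $(\id\otimes\Tr)(k)$ is bounded.
\end{definition}

\begin{proposition}\label{kernel}
Assume that there is an invariant kernel with support $1$. Let $\cA_0$ be the $*$-algebra generated by the elements $T_k(x)$, where $k$ is an invariant kernel and $x\in L^1(\cM)$. Let $\cA$ be its ultraweak closure.
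\begin{enumerate}
\item We have $1\in\cA$, and $\Tr$ is semifinite on $\cA$. The algebra $\cA$ is invariant under $\beta$, and under every trace preserving automorphism of $\cM$ that commutes with $\beta$.
\item Let $y\in\cM_+$ have finite trace, let $\varepsilon>0$, and put
$$S=\{s\in\Lambda\mid\Tr(\beta_s(y)y)\ge\varepsilon\}.$$
Then $\{\beta_s(b)\mid s\in S\}$ is relatively compact in the strong operator topology, for every $b\in\cA$.
\end{enumerate}
\end{proposition}

{\it Proof.} Write $L^p=L^p(\cM)$. Let $k$ be an invariant kernel with $(\id\otimes\Tr)(k)\le c$. Then $T_k$ commutes with $\beta$. For $x\in L^1_+$ we have $\|T_k(x)\|\le\|k\|\|x\|_1$ and $\Tr(T_k(x))\le c\|x\|_1$. So $T_k:L^1\to L^2$ is bounded.

Let $a\in\cM\cap L^2$. Then $k(a\otimes1)$ and $(a\otimes1)k$ belong to $L^2\otimes L^2$, with squared norm at most $c\|k\|\|a\|_2^2$. For $\xi,\eta\in\cM\cap L^1$ we have
\begin{align*}
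\Tr(T_k(a\xi)\eta)&=(\Tr\otimes\Tr)\big(k(a\otimes1)(\xi\otimes\eta)\big),\\
\Tr(T_k(\xi a)\eta)&=(\Tr\otimes\Tr)\big((a\otimes1)k(\xi\otimes\eta)\big).
\end{align*}
It follows that
\begin{equation}\label{HS}
\xi\mapsto T_k(a\xi)\ \text{ and }\ \xi\mapsto T_k(\xi a)\ \text{ are Hilbert--Schmidt operators on }L^2.
\end{equation}
If $k$ has support $1$, then the projections $k_l=1_{[1/l,\infty)}(k)\le lk$ are invariant kernels that increase to $1$. Hence
\begin{equation}\label{unit}
T_{k_l}(x)\to\Tr(x)1\ \text{ ultraweakly, for all }x\in L^1.
\end{equation}

(1) By \eqref{unit}, $1\in\cA$. Since $\cA_0\subset L^2$ is an ultraweakly dense $*$-subalgebra, $\Tr$ is semifinite on $\cA$ and $\cA_0$ is dense in $L^2(\cA)$. Invariance under $\beta$ is clear. If $\alpha$ preserves $\Tr$ and commutes with $\beta$, then $k'=(\id\otimes\alpha)(k)$ is an invariant kernel and $\alpha(T_k(x))=T_{k'}(x)$.

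(2) Let $(s_m)$ be a sequence in $S$, and write $\beta_m$ both for $\beta_{s_m}$ and for the unitary it defines on $L^2$. After passing to a subsequence, $\beta_m$ converges weakly to a contraction $W$ on $L^2$. Let $\mathcal D$ be the set of $d\in\cM\cap L^2$ for which $\beta_m(d)$ converges in $\|\cdot\|_2$. This is a $*$-algebra, and we will show that it contains $\cA_0$.

Put $x_m=y\beta_m^{-1}(y)$ and $x=yW^*(y)\in L^1$. Then $\Tr(x)=\lim_m\Tr(x_m)\ge\varepsilon$. Let $k$ be an invariant kernel. By \eqref{HS}, we have the $\|\cdot\|_2$-limits
$$T_k(x_m)\to T_k(x)\quad\text{and}\quad\beta_m(T_k(x_m))=T_k(\beta_m(y)y)\to T_k(W(y)y).$$
Hence $T_k(x)\in\mathcal D$. By \eqref{unit}, the ultraweak closure of $\mathcal D$ contains $1$. So the products $d\xi$, with $d\in\mathcal D$ and $\xi\in L^2$, span a dense subspace of $L^1$.

Fix such $d$ and $\xi$, and let $d'=\lim_m\beta_m(d)\in\cM\cap L^2$. Since $T_k:L^1\to L^2$ is bounded and commutes with $\beta$, we have
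$$\|\beta_m(T_k(d\xi))-T_k(d'\beta_m(\xi))\|_2\to0.$$
The sequence $T_k(d'\beta_m(\xi))$ converges in $\|\cdot\|_2$ by \eqref{HS}. Thus $T_k(d\xi)\in\mathcal D$. By density $T_k(L^1)\subset\mathcal D$, and so $\cA_0\subset\mathcal D$.

Therefore the unitaries $\beta_m$ converge strongly on $L^2(\cA)$. As $S=S^{-1}$, the same argument applies to their inverses. Hence $\beta_m(b)$ converges strongly on $L^2(\cA)$, for every $b\in\cA$. On bounded subsets of $\cA$, the strong topology is the same in all faithful normal representations. This proves (2).
\hfill$\blacksquare$

\section{Locating the comultiplication}

We return to Notation \ref{N:lattice}. The aim of this section is to prove \eqref{i1}. We start with a statement about homomorphisms defined on $\Gamma$.

\begin{proposition}\label{dichotomy}
Let $B$ be tracial and $1\le i\le n$. Put $\cR=B\ot M$ and $\cR_0=B\ot P_i$. Let $\pi:\Gamma\to\cU(\cR)$ be a homomorphism such that $\pi(\Gamma)'\cap\cR=\C$ and $\pi(\Gamma)''$ is not amenable relative to $\cR_0$.

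Then $\pi(\Sigma_j)''\prec^s\cR_0$ for some $1\le j\le n$.
\end{proposition}

{\it Proof.} Let $X\subset G$ be a Borel set of representatives for $G/\Gamma$, and normalize the Haar measure so that $X$ has measure one. The formula $gx=(g\cdot x)c(g,x)$ defines a measure preserving action of $G$ on $X$ and a cocycle $c:G\times X\to\Gamma$.

Put $L_j=p_j(\Gamma)$, $L=\prod_jL_j$ and $L_{\hat j}=\prod_{m\ne j}L_m$. The group $L$ is dense in $G$, so it acts ergodically on $X$. Regard $L$ as a countable discrete group, and let $\tilde B=L^\infty(X)\rtimes L$ with canonical unitaries $\{w_l\}_{l\in L}$. Put $\tilde\cR=\tilde B\ot\cR$ and $\tilde\cR_0=\tilde B\ot\cR_0$. By the cocycle identity,
$$U_l=(w_l\otimes1)\,\pi(c(l,\cdot\,))$$
defines a homomorphism $U:L\to\cU(\tilde\cR)$.

Let $\mathcal C=\langle\cR,e_{\cR_0}\rangle$, so that $\langle\tilde\cR,e_{\tilde\cR_0}\rangle=\tilde B\ot\mathcal C$. The unitaries $U_l$ normalize $L^\infty(X)\ot\mathcal C$. For $\xi$ in this algebra, we have
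\begin{equation}\label{induced}
(U_l\xi U_l^*)(l\cdot x)=\Ad\pi(c(l,x))(\xi(x)).
\end{equation}

{\bf Claim 1.} If $z\in U(L)'\cap\tilde\cR$ is a non-zero projection, then $U(L)''z$ is not amenable relative to $\tilde\cR_0$.

{\it Proof of Claim 1.} Otherwise there is a $U(L)$-central state $\psi$ on $\tilde B\ot\mathcal C$ that is normal on $\tilde\cR$. By ergodicity, $\psi$ restricts to the integral on $L^\infty(X)$.

Let $T\in\mathcal C_+$. For $f\in L^1(G)$ such that $x\mapsto\sum_\gamma|f(x\gamma)|$ is bounded, define $[f,T]\in L^\infty(X)\ot\mathcal C$ by
$$[f,T](x)=\sum_{\gamma\in\Gamma}f(x\gamma)\Ad\pi(\gamma)(T).$$
If $f\ge0$, then $0\le\psi([f,T])\le\|T\|\int_Gf$. So $f\mapsto\psi([f,T])$ extends to a bounded functional on $L^1(G)$. By \eqref{induced}, $U_l[f,T]U_l^*=[f(l^{-1}\cdot\,),T]$. The functional is therefore invariant under left translation by the dense subgroup $L$, and so it is a multiple of the integral. Taking $f=1_X$, we find that $\psi([f,T])=\psi(1\otimes T)\int_Gf$.

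Since $1\otimes\Ad\pi(\gamma)(T)=[1_{X\gamma},T]$ and $G$ is unimodular, the state $T\mapsto\psi(1\otimes T)$ on $\mathcal C$ is $\pi(\Gamma)$-central. Its restriction to $\cR$ is normal, and so equals $\tau$ because $\pi(\Gamma)'\cap\cR=\C$. This contradicts the hypothesis.
\hfill$\square$

{\bf Claim 2.} $U(L_{\hat j})''\prec\tilde\cR_0$ for some $j$.

{\it Proof of Claim 2.} Let $z_j$ be the projection that Lemma \ref{tight}(3) associates with $U(L_j)$. It commutes with $U(L)$. If $z_j=1$ for all $j$, then $U(L)$ is tight by Lemma \ref{tight}(2), and the claim follows. If $z_j\ne1$ for some $j$, apply Lemma \ref{commuting} to $U(L_j)''(1-z_j)$ and $U(L_{\hat j})''(1-z_j)$, and use Claim 1.
\hfill$\square$

Fix $j$ as in Claim 2. By Lemma \ref{tight}(1), there are a compact set $C\subset G_i$ and $\kappa>0$ such that
$$\int_X\Tr\big(\Ad\pi(c(l,x))(e_{\cR_0})\,\Pi_C\big)\,dx=\int_X\|\Pi_C\pi(c(l,x))\|_2^2\,dx\ge\kappa$$
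for all $l\in L_{\hat j}$. Let $\xi$ be the element of minimal norm in the closed convex hull of $\{U_l(1\otimes e_{\cR_0})U_l^*\mid l\in L_{\hat j}\}$ inside $L^2(X,L^2(\mathcal C))$. It is positive and $L_{\hat j}$-invariant. It is non-zero since $\langle\xi,1\otimes\Pi_C\rangle\ge\kappa$.

Extend $\xi$ to $G$ by $\xi(x\gamma)=\Ad\pi(\gamma^{-1})(\xi(x))$. By \eqref{induced}, the extension is invariant under left translation by $L_{\hat j}$, which is dense in $\prod_{m\ne j}G_m$. So it is a function on $G_j$, and it satisfies
$$\xi(hp_j(\gamma))=\Ad\pi(\gamma^{-1})(\xi(h))\quad\text{for all $\gamma\in\Gamma$ and almost all }h\in G_j.$$
As $p_j(\Gamma)$ is dense, $\|\xi(h)\|_2$ is a non-zero constant. The vector $\int_{K_j}\xi(h)\,dh\in L^2(\mathcal C)$ is $\pi(\Sigma_j)$-central, and it is non-zero by positivity. Thus $\pi(\Sigma_j)''\prec\cR_0$.

Finally, $\Sigma_j$ is commensurated by $\Gamma$. So the non-zero projection that Lemma \ref{tight}(3) associates with $\pi(\Sigma_j)$ commutes with $\pi(\Gamma)$, and hence equals $1$.
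\hfill$\blacksquare$

Let $N=L(\Lambda)$ for a countable group $\Lambda$, with comultiplication $\Delta(v_s)=v_s\otimes v_s$. We write $x=\sum_sx_sv_s$ for the Fourier expansion of $x\in N$.

\begin{lemma}\label{fourier}
For von Neumann subalgebras $A\subset qNq$ and $Q\subset N$, the following are equivalent.
\begin{enumerate}
\item $\Delta(A)\prec N\ot Q$.
\item $(\Delta\otimes\id)\Delta(A)\prec N\ot N\ot Q$.
\item There are a finite set $F\subset N$ and $\kappa>0$ such that $y=\sum_{a\in F}ae_Qa^*$ satisfies
$$\sum_{s\in\Lambda}|x_s|^2\Tr(v_syv_s^*y)\ge\kappa\quad\text{for all }x\in\cU(A).$$
\end{enumerate}
Moreover, if $A$ is diffuse, then $\Delta(A)\nprec N\otimes1$.
\end{lemma}

{\it Proof.} When testing (1) or (2) with Theorem \ref{corner}(1), we may take the finite set in the last tensor factor. For $a,b,x\in N$, we have
$$\|E_{N\ot Q}((1\otimes a^*)\Delta(x)(1\otimes b))\|_2^2=\sum_s|x_s|^2\|E_Q(a^*v_sb)\|_2^2,$$
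and the corresponding expression with three legs has the same value. Also, $\Tr(v_syv_s^*y)=\sum_{a,b\in F}\|E_Q(a^*v_sb)\|_2^2$. This proves the equivalence. When $Q=\C$, the last function of $s$ vanishes at infinity, so (3) fails along any sequence of unitaries that tends weakly to $0$.
\hfill$\blacksquare$

\begin{theorem}\label{comult}
Suppose that $N=L(\Lambda)=M^t$, and put $Q_i=P_i^t\subset N$. Then $\Delta(Q_i)\prec N\ot Q_i$ for all $1\le i\le n$.
\end{theorem}

{\it Proof.} Since $N$ is a factor, $\Lambda$ is icc and $\Delta(N)'\cap N\ot N=\C$. Suppose that $\Delta(N)$ is amenable relative to $N\ot Q_i$. Restricting the central state to $1\otimes\langle N,e_{Q_i}\rangle$ shows that $N$ is amenable relative to $Q_i$. Then $M$ is amenable relative to $P_i$, which Lemma \ref{regular}(1) excludes.

Let $\Theta:M\to N\ot M$ be the amplification of $\Delta$ by $1/t$. Write $j\to i$ if $\Theta(P_j)\prec N\ot P_i$, or equivalently $\Delta(Q_j)\prec N\ot Q_i$. As at the end of the proof of Proposition \ref{dichotomy}, these relations then hold with $\prec^s$. By that proposition, applied to $\pi(\gamma)=\Theta(u_\gamma)$, we can choose $j(i)\to i$ for every $i$.

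Any such choice $i\mapsto j(i)$ is a bijection. Indeed, suppose that it omits the value $j_0$, and put $\Sigma=\bigcap_{j\ne j_0}\Sigma_j$. Then $\{\Theta(u_\gamma)\mid\gamma\in\Sigma\}$ is $p_i$-tight for all $i$. Since $\Gamma$ is discrete, this gives $\Theta(L(\Sigma))\prec N\otimes1$. But $\Sigma$ is infinite, so this contradicts the last assertion of Lemma \ref{fourier}. A bijection cannot be changed at a single point and remain a bijection, so $j(i)$ is the only index $j$ with $j\to i$.

The relation $\to$ is transitive. To see this, let $l\to j$ and $j\to i$. Then
$$(\id\otimes\Delta)\Delta(Q_l)\prec N\ot\Delta(Q_j)\prec^sN\ot N\ot Q_i.$$
Coassociativity, Lemma \ref{va} and Lemma \ref{fourier} give $l\to i$. Consequently $j(j(i))=j(i)$, and so $j(i)=i$.
\hfill$\blacksquare$

\section{Proof of Theorem \ref{A}}

We keep Notation \ref{N:lattice}. The group $\Gamma$ is icc by Lemma \ref{irreducible}. Put $H=G_1$, $K=K_1$, $\Sigma=\Sigma_1$ and $P=P_1$. We identify $\Gamma$ with the dense subgroup $p_1(\Gamma)<H$, and normalize the Haar measure of $H$ so that $K$ has measure one.

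Let $\theta:L(\Lambda)\to M^t$ be a $*$-isomorphism, so that $\Lambda$ is icc. Let $d=\lceil t\rceil$, and take a projection $r\in\mathbb M_d\otimes P$ with $(\Tr\otimes\tau)(r)=t$. We suppress $\theta$ and write
$$N=L(\Lambda)=r(\mathbb M_d\otimes M)r,\qquad Q=r(\mathbb M_d\otimes P)r.$$
Then $Q'\cap N=\C$ by Lemma \ref{irreducible}, and $\Delta(Q)\prec N\ot Q$ by Theorem \ref{comult}.

Let $\cM_0=L^\infty(H)\rtimes\Gamma$ be the crossed product for left translation, with the trace given by the Haar measure. The formula $\alpha_h(fu_\gamma)=f(\,\cdot\,h)u_\gamma$ defines a continuous trace preserving action of $H$ on $\cM_0$, whose fixed point algebra is $M$. For a compact open subgroup $K'<H$, the fixed point algebra is
$$\cM_0^{K'}=\ell^\infty(H/K')\rtimes\Gamma=\langle M,e_{L(\Gamma\cap K')}\rangle,$$
with Jones projection $1_{K'}$. Lemma \ref{irreducible} gives $M'\cap\cM_0^{K'}=\C$. Averaging over smaller and smaller $K'$, we get $M'\cap\cM_0=\C$.

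Put $\cM=r(\mathbb M_d\otimes\cM_0)r$. We still write $\alpha$ for the action of $H$ on $\cM$, and we put $\beta_s=\Ad v_s$ for $s\in\Lambda$. These actions commute, and
$$\cM^H=N,\qquad\cM^\Lambda=\C,\qquad\cM^K=\langle N,e_Q\rangle,\quad\text{where }e_Q=r(1\otimes1_K).$$
We normalize the trace of $\cM$ by $\Tr(e_Q)=1$. Note that $\int_H\alpha_h(e_Q)\,dh=1$.

{\bf Claim 1.} The action $\beta$ on $\cM$ has an invariant kernel with support $1$.

{\it Proof of Claim 1.} The map $x\mapsto\bar x=\sum_s\overline{x_s}v_s$ is an antilinear $*$-automorphism of $N$. Condition (3) of Lemma \ref{fourier} involves only the numbers $|x_s|$, so $\Delta(\bar Q)\prec N\ot Q$. Take a non-zero projection $k_0\in N\ot\langle N,e_Q\rangle$ that commutes with $\Delta(\bar Q)$ and satisfies $(\tau\otimes\Tr)(k_0)<\infty$.

Define a self-adjoint unitary $Z$ on $\ell^2(\Lambda)\otimes\ell^2(\Lambda)$ by $Z(\delta_s\otimes\delta_{s'})=\delta_{s^{-1}}\otimes\delta_{s^{-1}s'}$. It commutes with $1\otimes JNJ$, fixes $\delta_e\otimes\ell^2(\Lambda)$ pointwise, and satisfies $Z\Delta(v_s)Z=Jv_sJ\otimes1$. Hence
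$$Z\Delta(\bar x)Z=JxJ\otimes1\quad\text{for all }x\in N.$$
The projection $k_0$ commutes with $\Delta(\bar Q)$, $JNJ\otimes1$ and $1\otimes JQJ$. So $k_1=Zk_0Z$ commutes with $JQJ\otimes1$, $\Delta(N)$ and $1\otimes JQJ$. In other words, $k_1$ belongs to $\cM^K\ot\cM^K$ and is invariant under $\beta\otimes\beta$.

The partial trace $(\id\otimes\Tr)(k_1)$ is $\beta$-invariant, so it is a scalar in $[0,\infty]$. To compute it, apply the vector state $\omega$ of $\delta_e$ on $\cM^K=\langle N,e_Q\rangle$. Since $(\omega\otimes\id)(k_1)=(\omega\otimes\id)(k_0)$, the scalar is $(\tau\otimes\Tr)(k_0)<\infty$. Thus $k_1$ is a non-zero invariant kernel.

Choose a dense sequence $(g_m,h_m)$ in $H\times H$. Then $k=\sum_m2^{-m}(\alpha_{g_m}\otimes\alpha_{h_m})(k_1)$ is an invariant kernel. Its support is fixed by $H\times H$ and by $\beta\otimes\beta$. So the support lies in $\Delta(N)'\cap N\ot N=\C$.
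\hfill$\square$

Let $\cA\subset\cM$ be the subalgebra given by Proposition \ref{kernel}. It is invariant under $\alpha$ and $\beta$, and $\beta$ is ergodic on it. We now show that $\alpha$ is ergodic on it as well.

{\bf Claim 2.} $\cA\cap N=\C$.

{\it Proof of Claim 2.} Let $\Lambda_0<\Lambda$ be generated by the Fourier supports of the elements of $\cA\cap N$. This subgroup is normal, because $\cA\cap N$ is $\beta$-invariant. We must show that it is trivial.

Take $y\in\langle N,e_Q\rangle\subset\cM$ and $\kappa>0$ from Lemma \ref{fourier}(3), applied with $A=Q$. Put $S=\{s\in\Lambda\mid\Tr(\beta_s(y)y)\ge\kappa/2\}$. Since $\Tr(\beta_s(y)y)\le\Tr(y^2)$, we have
\begin{equation}\label{mass}
\sum_{s\in S}|x_s|^2\ge\frac{\kappa}{2\Tr(y^2)}\quad\text{for all }x\in\cU(Q).
\end{equation}

Let $b\in\cA\cap N$. By Proposition \ref{kernel}(2), the set $\{v_sbv_s^*\mid s\in S\}$ is relatively compact in $\ell^2(\Lambda)$, so its elements have uniformly small tails. Hence $\{ss's^{-1}\mid s\in S\}$ is finite whenever $b_{s'}\ne0$. Taking products and inverses, the same holds for all $s'\in\Lambda_0$.

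Let $\Lambda_1<\Lambda_0$ be finitely generated, and let $\Lambda_2$ be its centralizer in $\Lambda$. By the previous paragraph, $S$ is covered by finitely many left cosets of $\Lambda_2$. So \eqref{mass} gives $Q\prec L(\Lambda_2)$. By Lemma \ref{va}, $L(\Lambda_2)'\cap N\prec Q'\cap N=\C$. The algebra $L(\Lambda_2)'\cap N$ is therefore not diffuse. As it contains $L(\Lambda_1)$, the group $\Lambda_1$ is finite.

Thus $\Lambda_0$ is locally finite, and $L(\Lambda_0)\subset N$ is amenable and regular. Lemma \ref{regular}(2), with $\Gamma'=\Gamma$ and $B=\mathbb M_d$, shows that no sequence of unitaries in $L(\Lambda_0)$ tends weakly to $0$. So $\Lambda_0$ is finite. Since $\Lambda$ is icc, $\Lambda_0$ is trivial.
\hfill$\square$

For $a\in\cA_+$, Claim 2 implies that $\int_H\alpha_h(a)\,dh$ is a scalar in $[0,\infty]$. Applying the state $\Tr(\,\cdot\,e_Q)$, and using $\int_H\alpha_{h^{-1}}(e_Q)\,dh=1$, we see that this scalar is $\Tr(a)$. So Theorem \ref{translation} applies. It gives a $*$-isomorphism $\iota:L^\infty(H)\to\cA$ and a homomorphism $\varphi:\Lambda\to H$ such that
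\begin{equation}\label{cov}
\alpha_h(\iota(1_Y))=\iota(1_{Yh^{-1}})\quad\text{and}\quad v_s\iota(1_Y)v_s^*=\iota(1_{\varphi(s)Y})
\end{equation}
for all Borel sets $Y\subset H$, all $h\in H$ and all $s\in\Lambda$. Put $f=\iota(1_K)$. Then $f\in\cM^K$, and $\Tr(f)=1$ because $\int_H\alpha_h(f)\,dh=1$.

{\bf Claim 3.} $\cA f$ is regular in $f\cM f$.

{\it Proof of Claim 3.} We first check that $\cM=\cA\vee N$. Let $K'<H$ be a compact open subgroup, let $g,g'\in H$, and let $x\in\iota(1_{gK'})\cM^{K'}\iota(1_{g'K'})$. As $h$ runs through $H/K'$, the elements $\alpha_h(x)$ have pairwise orthogonal left supports and pairwise orthogonal right supports, by \eqref{cov}. Their sum is therefore an element $x'\in\cM^H=N$, and $x=x'\iota(1_{g'K'})$. Hence $\cA\vee N$ contains every $\cM^{K'}$, and so it equals $\cM$.

It follows that the elements $fav_sf$, with $a\in\cA$ and $s\in\Lambda$, span an ultraweakly dense subspace of $f\cM f$. By \eqref{cov}, such an element vanishes unless $\varphi(s)\in K$. In that case $v_sf$ is a unitary of $f\cM f$ that normalizes $\cA f$.
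\hfill$\square$

We now represent $\cA$ on the $N$-$M$-bimodule $\cH=r(\C^d\otimes\ell^2(\Gamma))$. Each algebra $\cM_0^{K'}$ has a normal representation on $\ell^2(\Gamma)$, in which $M$ acts by left multiplication and a function on $H/K'$ acts through its restriction to $\Gamma$. These representations are compatible as $K'$ varies. They define a $*$-representation $\varpi$ of $\bigcup_{K'}\mathbb M_d\otimes\cM_0^{K'}$ on $\C^d\otimes\ell^2(\Gamma)$. If $R_\gamma$ denotes right multiplication by $u_\gamma^*$, then
$$\varpi(\alpha_\gamma(x))=R_\gamma\varpi(x)R_\gamma^*\quad\text{for all }\gamma\in\Gamma.$$

For a compact open set $Y\subset H$, put $E(Y)=\varpi(\iota(1_Y))$. Since $\varpi$ is normal on $\cM^K$, the projections $E(gK)$ add up to the identity of $\cH$. So we obtain a non-degenerate representation of $C_0(H)$, that is, a projection valued Borel measure $E$ on $H$ acting on $\cH$. Put $\cH_g=E(\{g\})\cH$. By \eqref{cov},
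\begin{equation}\label{atoms}
v_s\cH_gu_\gamma=\cH_{\varphi(s)g\gamma}\quad\text{for all }s\in\Lambda,\ g\in H,\ \gamma\in\Gamma.
\end{equation}

{\bf Claim 4.} $\cH_g\ne0$ for some $g\in H$.

{\it Proof of Claim 4.} Since $\cM^K$ is a factor, there is $w\in\cM^K$ with $w^*w=f$ and $ww^*=e_Q$. Put $B=\mathbb M_d\otimes L^\infty(K)$. Then $e_Q\cM e_Q$ is a corner of $B\rtimes\Sigma$. The latter is a factor, because $\Sigma$ acts freely and ergodically on $K$. By Claim 3, $w\cA w^*$ is a regular abelian subalgebra of this corner. Lemma \ref{regular}(2) provides a finite set $F\subset\Sigma$ such that
\begin{equation}\label{lower}
\inf_\phi\sum_{\gamma\in F}\|E_B(u_\gamma^*w\iota(\phi)w^*)\|_2^2>0,
\end{equation}
where $\phi$ runs over the locally constant functions $K\to\{\pm1\}$.

Let $\xi_1,\dots,\xi_d$ be the standard basis of $\C^d\otimes\delta_e$. If $x\in B\rtimes\Sigma$ is fixed by an open subgroup of $K$, then the $(a,b)$ entry of the matrix valued function $E_B(x)$ at $h\in K$ is $\langle\varpi(\alpha_h(x))\xi_b,\xi_a\rangle$. Since $u_\gamma$ and $w$ are fixed by $K$, for $x=u_\gamma^*w\iota(\phi)w^*$ this entry equals
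$$\int_K\phi(gh)\,d\mu(g),\qquad\text{where }\mu=\langle E(\,\cdot\,)\varpi(w^*)\xi_b,\varpi(w^*u_\gamma)\xi_a\rangle.$$
The measure $\mu$ does not depend on $\phi$ or $h$. So \eqref{lower} gives $\kappa>0$ and finitely many complex measures $\mu_1,\dots,\mu_m$ of this form such that
$$\sum_{l=1}^m\int_K\Big|\int_K\phi(gh)\,d\mu_l(g)\Big|^2dh\ge\kappa\quad\text{for all }\phi.$$

Let $K'<K$ be an open normal subgroup. Average this inequality over all choices of signs $\phi$ on the cosets of $K'$. We get
$$\kappa\le\sum_{l=1}^m\sum_{Y\in K/K'}|\mu_l(Y)|^2\le\sum_{l=1}^m\|\mu_l\|\max_{Y\in K/K'}|\mu_l(Y)|.$$
If $E$ had no atoms, then the $\mu_l$ would have none either, and the right side would tend to $0$ as $K'$ shrinks to $\{e\}$. So $E$ has an atom.
\hfill$\square$

Fix $g$ as in Claim 4. The bimodule $\cH$ is irreducible. By \eqref{atoms}, it is therefore the orthogonal direct sum of the spaces $\cH_h$ with $h\in\varphi(\Lambda)g\Gamma$. These spaces all have the same dimension $m$. Let $a$ and $b$ be the numbers of cosets of the form $h\Gamma$ and $\varphi(\Lambda)h$, respectively, that are contained in $\varphi(\Lambda)g\Gamma$.

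The group $\Gamma$ permutes the summands freely. So the right $M$-module $\cH$ is a direct sum of $ma$ copies of $\ell^2(\Gamma)$. Its $M$-dimension is $t$, and hence $t=ma$. In particular $m<\infty$.

The kernel of $\varphi$ preserves the finite dimensional space $\cH_g$. Since $\cH$ is contained in a multiple of the regular representation of $\Lambda$, this kernel is finite. It is then trivial, as $\Lambda$ is icc. So $\Lambda$ also permutes the summands freely, and the left $N$-module $\cH$ is a direct sum of $mb$ copies of $\ell^2(\Lambda)$. Its $N$-dimension is $1/t$, and hence $1/t=mb$.

We conclude that $t=m=a=b=1$. Thus $\cH=L^2(M)$ and $\varphi(\Lambda)g=g\Gamma$, so that $\delta(s)=g^{-1}\varphi(s)g$ is an isomorphism from $\Lambda$ onto $\Gamma$. Let $\xi$ be a unit vector spanning $\cH_g$. By \eqref{atoms}, there are scalars $\chi(s)\in\mathbb T$ with
$$v_s\xi=\chi(s)\,\xi u_{\delta(s)}\quad\text{for all }s\in\Lambda,$$
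and $\chi$ is a character. The element $\xi^*\xi\in L^1(M)$ commutes with every $u_\gamma$, so it equals $1$. Hence $\xi$ is a unitary in $M$, and $v_s=\chi(s)\xi u_{\delta(s)}\xi^*$ for all $s\in\Lambda$.
\hfill$\blacksquare$

\medskip

{\it Proof of Corollary \ref{B}.} The automorphism group of a regular tree of finite degree at least three belongs to $\mathscr H$ and has trivial amenable radical. This gives (1). The groups in (2) are lattices in a product of two such groups \cite{BM00}, and their projections are injective by simplicity.

A group as in (3) acts faithfully on each of its two buildings. It is a lattice in the product of its closures $G_+$ and $G_-$ in their automorphism groups \cite{Re99}. The chamber graphs of the buildings have bounded degree, and they are hyperbolic because the Weyl group is \cite[Chapter 18]{Da08}. The groups $G_\pm$ are non-amenable and topologically simple \cite{Re04}. So Theorem \ref{A} applies.

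The groups in (3) are simple \cite{CR09}. If all entries of the Coxeter matrix are finite and the field is large enough, then they are finitely presented \cite{AM97} and have property (T) \cite{DJ02}. For instance, one can take the Weyl group to be the $(4,4,4)$ triangle group.
\hfill$\blacksquare$

\medskip

{\it Proof of Corollary \ref{C}.} Apply Theorem \ref{A} with $\Lambda=\Gamma$. It shows that the fundamental group is trivial, and that every automorphism of $L(\Gamma)$ is, up to an inner one, of the form $u_\gamma\mapsto\chi(\gamma)u_{\delta(\gamma)}$.

Suppose that an automorphism of this form equals $\Ad w$. The moduli of the Fourier coefficients of $w$ are invariant under the maps $g\mapsto\delta(\gamma)g\gamma^{-1}$, so every point of the Fourier support has a finite orbit. If $g$ and $g'$ are two such points, then $g^{-1}g'$ has a finite conjugacy class, and so $g=g'$. Hence $\delta$ is inner and $\chi$ is trivial. This computes $\Out(L(\Gamma))$.

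Finally, $\Gamma$ has trivial amenable radical by Lemma \ref{density}, so $C^*_r(\Gamma)$ has a unique tracial state \cite{BKKO14}. Any $*$-isomorphism $C^*_r(\Lambda)\to C^*_r(\Gamma)$ therefore preserves the canonical traces. It extends to an isomorphism $L(\Lambda)\to L(\Gamma)$, and Theorem \ref{A} applies.
\hfill$\blacksquare$

\begin{thebibliography}{BKKO14}

\bibitem[AM97]{AM97} P. Abramenko and B. M\"uhlherr, {\it Pr\'esentations de certaines BN-paires jumel\'ees comme sommes amalgam\'ees}, C. R. Acad. Sci. Paris {\bf 325} (1997).

\bibitem[BDL14]{BDL14} U. Bader, B. Duchesne and J. L\'ecureux, {\it Amenable invariant random subgroups}, Israel J. Math. {\bf 213} (2016).

\bibitem[BV12]{BV12} M. Berbec and S. Vaes, {\it W$^*$-superrigidity for group von Neumann algebras of left-right wreath products}, Proc. Lond. Math. Soc. {\bf 108} (2014).

\bibitem[BKKO14]{BKKO14} E. Breuillard, M. Kalantar, M. Kennedy and N. Ozawa, {\it C$^*$-simplicity and the unique trace property for discrete groups}, Publ. Math. IH\'ES {\bf 126} (2017).

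\bibitem[BDV17]{BDV17} A. Brothier, T. Deprez and S. Vaes, {\it Rigidity for von Neumann algebras given by locally compact groups and their crossed products}, Comm. Math. Phys. {\bf 361} (2018).

\bibitem[BO08]{BO08} N. Brown and N. Ozawa, {\it C$^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.

\bibitem[BM00]{BM00} M. Burger and S. Mozes, {\it Lattices in product of trees}, Publ. Math. IH\'ES {\bf 92} (2000).

\bibitem[CR09]{CR09} P.-E. Caprace and B. R\'emy, {\it Simplicity and superrigidity of twin building lattices}, Invent. Math. {\bf 176} (2009).

\bibitem[CdSS15]{CdSS15} I. Chifan, R. de Santiago and T. Sinclair, {\it W$^*$-rigidity for the von Neumann algebras of products of hyperbolic groups}, Geom. Funct. Anal. {\bf 26} (2016).

\bibitem[CI17]{CI17} I. Chifan and A. Ioana, {\it Amalgamated free product rigidity for group von Neumann algebras}, Adv. Math. {\bf 329} (2018).

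\bibitem[CIOS21]{CIOS21} I. Chifan, A. Ioana, D. Osin and B. Sun, {\it Wreath-like products of groups and their von Neumann algebras I: W$^*$-superrigidity}, Ann. of Math. {\bf 198} (2023).

\bibitem[Co76]{Co76} A. Connes, {\it Classification of injective factors}, Ann. of Math. {\bf 104} (1976).

\bibitem[Da08]{Da08} M. Davis, {\it The geometry and topology of Coxeter groups}, Princeton Univ. Press, 2008.

\bibitem[Da01]{Da01} A. Davydov, {\it Galois algebras and monoidal functors between categories of representations of finite groups}, J. Algebra {\bf 244} (2001).

\bibitem[DC11]{DC11} K. De Commer, {\it Galois objects and cocycle twisting for locally compact quantum groups}, J. Operator Theory {\bf 66} (2011).

\bibitem[DD25]{DD25} C. Ding and D. Drimbe, {\it Relative solidity for biexact groups in measure equivalence}, arXiv:2503.24167.

\bibitem[Dr19]{Dr19} D. Drimbe, {\it Orbit equivalence rigidity for product actions}, arXiv:1905.07642.

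\bibitem[DHI16]{DHI16} D. Drimbe, D. Hoff and A. Ioana, {\it Prime II$_1$ factors arising from irreducible lattices in products of rank one simple Lie groups}, J. Reine Angew. Math. {\bf 757} (2019).

\bibitem[Dy93]{Dy93} K. Dykema, {\it Free products of hyperfinite von Neumann algebras and free dimension}, Duke Math. J. {\bf 69} (1993).

\bibitem[DJ02]{DJ02} J. Dymara and T. Januszkiewicz, {\it Cohomology of buildings and their automorphism groups}, Invent. Math. {\bf 150} (2002).

\bibitem[EG01]{EG01} P. Etingof and S. Gelaki, {\it Isocategorical groups}, Int. Math. Res. Not. (2001).

\bibitem[Fu99]{Fu99} A. Furman, {\it Gromov's measure equivalence and rigidity of higher rank lattices}, Ann. of Math. {\bf 150} (1999).

\bibitem[IPV10]{IPV10} A. Ioana, S. Popa and S. Vaes, {\it A class of superrigid group von Neumann algebras}, Ann. of Math. {\bf 178} (2013).

\bibitem[IPR19]{IPR19} I. Ishan, J. Peterson and L. Ruth, {\it Von Neumann equivalence and properly proximal groups}, arXiv:1910.08682.

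\bibitem[IK02]{IK02} M. Izumi and H. Kosaki, {\it On a subfactor analogue of the second cohomology}, Rev. Math. Phys. {\bf 14} (2002).

\bibitem[KV15]{KV15} A. Krogager and S. Vaes, {\it A class of II$_1$ factors with exactly two group measure space decompositions}, J. Math. Pures Appl. {\bf 108} (2017).

\bibitem[MS02]{MS02} N. Monod and Y. Shalom, {\it Orbit equivalence rigidity and bounded cohomology}, Ann. of Math. {\bf 164} (2006).

\bibitem[OA26a]{OA26a} OpenAI, {\it Arithmeticity of twisted finite correspondences for lattices over local fields}, preprint (2026), github.com/openai/math.

\bibitem[OA26b]{OA26b} OpenAI, {\it The arithmetic category and stable recovery of lattice factors}, preprint (2026), github.com/openai/math.

\bibitem[OP07]{OP07} N. Ozawa and S. Popa, {\it On a class of II$_1$ factors with at most one Cartan subalgebra}, Ann. of Math. {\bf 172} (2010).

\bibitem[Po03]{Po03} S. Popa, {\it Strong rigidity of II$_1$ factors arising from malleable actions of w-rigid groups, I}, Invent. Math. {\bf 165} (2006).

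\bibitem[PV09]{PV09} S. Popa and S. Vaes, {\it Group measure space decomposition of II$_1$ factors and W$^*$-superrigidity}, Invent. Math. {\bf 182} (2010).

\bibitem[PV11]{PV11} S. Popa and S. Vaes, {\it Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of free groups}, Acta Math. {\bf 212} (2014).

\bibitem[PV12]{PV12} S. Popa and S. Vaes, {\it Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of hyperbolic groups}, J. Reine Angew. Math. {\bf 694} (2014).

\bibitem[Ra72]{Ra72} M. S. Raghunathan, {\it Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem[Re99]{Re99} B. R\'emy, {\it Construction de r\'eseaux en th\'eorie de Kac--Moody}, C. R. Acad. Sci. Paris {\bf 329} (1999).

\bibitem[Re04]{Re04} B. R\'emy, {\it Topological simplicity, commensurator super-rigidity and non-linearities of Kac--Moody groups}, Geom. Funct. Anal. {\bf 14} (2004).

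\bibitem[Sh00]{Sh00} Y. Shalom, {\it Rigidity of commensurators and irreducible lattices}, Invent. Math. {\bf 141} (2000).

\bibitem[Ta03]{Ta03} M. Takesaki, {\it Theory of operator algebras II}, Springer, 2003.

\bibitem[Va08]{Va08} S. Vaes, {\it Explicit computations of all finite index bimodules for a family of II$_1$ factors}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 41} (2008).

\bibitem[Va10]{Va10} S. Vaes, {\it One-cohomology and the uniqueness of the group measure space decomposition of a II$_1$ factor}, Math. Ann. {\bf 355} (2013).

\bibitem[Zh26]{Zh26} S. Zhou, {\it ICC property (T) groups without W$^*$-superrigidity}, arXiv:2608.02327.

\end{thebibliography}

\end{document}
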